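# A plane curve group that contains every finitely presented group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an irreducible complex plane curve, with only nodes and ordinary cusps, such that the fundamental group of its complement contains every finitely presented group. This answers negatively Zariski's question whether such groups are residually finite. We also prove that every finitely presented group embeds in the fundamental group of a smooth projective surface. In particular, there are Kähler groups with unsolvable word problem.

## 1. Introduction

A *plane curve group* is a group $\pi_1(\mathbb P^2\setminus C)$, where $C$ is a complex algebraic curve. Since Zariski, the topology of plane curves has been studied largely through finite Galois covers. Shirane's splitting numbers [Shir] are an example. Two questions underlie this method. How complicated can a plane curve group be? And do the finite covers see all of it, that is, is it residually finite? The second question goes back to Zariski.

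**Previous results.** The group of a nodal curve is abelian (Fulton and Deligne [De]). Ye and Zhu [YZ] proved that the groups of curves of degree at most five are linear, hence residually finite, and they record the general question as open.

For smooth projective varieties, Toledo [To] found fundamental groups that are not residually finite. Hu and Wu [HuW] recently found infinite ones with no nontrivial finite quotient. These groups are quotients of finite index subgroups of plane curve groups. That does not settle Zariski's question, because residual finiteness does not pass to quotients.

Every finitely presented group is the fundamental group of an irreducible *singular* projective surface (Kapovich [Ka]). In the smooth case, to my knowledge, not even one example with unsolvable word problem was known; see [LT] for results on Dehn functions.

**New results.**

**Theorem A.** *There is an irreducible curve $C\subset\mathbb P^2$, with only nodes and ordinary cusps, such that $\pi_1(\mathbb P^2\setminus C)$ contains a copy of every finitely presented group.*

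**Theorem B.** *Every finitely presented group embeds in the fundamental group of a smooth complex projective surface.*

**Theorem C.** *Let $Y$ be a smooth projective surface. There is an irreducible plane curve $C$, with only nodes and ordinary cusps, such that every subgroup $G\le\pi_1(Y)$ with $H_1(G;\mathbb Z)=H_2(G;\mathbb Z)=0$ embeds in $\pi_1(\mathbb P^2\setminus C)$.*

Theorems B and C imply Theorem A. Indeed, some finitely presented group contains all finitely presented groups [Hi], and it embeds in a finitely presented acyclic group [BDM].

**Corollary.**

1. *The group in Theorem A is neither residually finite nor linear. The intersection of its finite index subgroups contains every finitely presented group.*
2. *There are plane curve groups and Kähler groups with unsolvable word problem.*
3. *A finitely generated group embeds in a plane curve group if and only if it is recursively presented. The same holds for Kähler groups.*

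For (1), every finitely presented group embeds in a finitely presented group without nontrivial finite quotients [Br], and finitely generated linear groups are residually finite. Parts (2) and (3) follow from the Novikov–Boone theorem and from [Hi].

The proof gives no explicit bound on the degree of $C$, and it says nothing about line arrangements.

**Method.** We work with negatively curved branched covers of the ball quotient $\overline M_{0,5}$. Lefschetz thimbles of the fibration $M_{0,5}\to M_{0,4}$ assemble into a convex building $Z$. Any finitely presented $G$ is the quotient of a lattice $H$ of such a building by its torsion (§3). Since $H$ lies in the image of the fibre group, Wise's theory gives a branched cover in which $Z$ is far from all its other translates (§4). Resolving finitely many singular points then kills the torsion of $H$ and imposes no further relation on $H$ (§5). Theorem C is proved independently in §6.

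Killing powers of vanishing cycles in a fibred surface is an idea of Bogomolov and Katzarkov [BK]. Producing all finitely presented groups by killing torsion in lattices is the idea of Panov and Petrunin's telescopic actions [PP]. The combination of Allcock's curvature theorem with developability is also used in [HuW].

## 2. Branched covers of a ball quotient

### The fibration

Let $M=M_{0,5}$. Normalize $x_1=0$, $x_3=\infty$, $x_5=1$, and put $u=x_2$, $v=1/x_4$. The compactification $\overline M$ is the blow-up of $\mathbb P^1\times\mathbb P^1$ at $(1,1)$, $(0,\infty)$ and $(\infty,0)$. Its boundary consists of ten curves $D_{ij}$ with normal crossings. Among them, $D_{12}$, $D_{34}$, $D_{24}$ are the strict transforms of $u=0$, $v=0$, $uv=1$, and $D_{13}$ is the exceptional curve over $(1,1)$.

The group $\Gamma=\pi_1(M)$ is the pure mapping class group of the five-punctured sphere, and is generated by Dehn twists. In §§2–5, a *curve* $\delta$ is an isotopy class of essential simple closed curves on this sphere. It has *type $ij$* if it separates $x_i,x_j$ from the other three punctures. The twists $T_\delta$ of type $ij$ are the meridians of $D_{ij}$.

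Forgetting $x_5$ is the map $(u,v)\mapsto uv$. It gives the Birman sequence
$$1\to\Sigma\to\Gamma\xrightarrow{\,p\,}F\to1 .$$
Here $\Sigma=\pi_1(S,x_5)$, where $S$ is the four-punctured sphere, and $F$ is free of rank two. Write $\bar\delta$ for the image of $\delta$ in $S$, which may be peripheral. For a non-contractible simple closed curve $\gamma\subset S$ and $n\ge1$, put
$$\mathcal N(\gamma,n)=\langle T_\delta^{\,n}:\bar\delta=\gamma\rangle\le\Gamma .$$
We use two standard facts (see [FM, Ch. 3–4]).

**(N1)** $\mathcal N(\gamma,n)$ is normalized by $\Sigma$, contains $\gamma^n\in\Sigma$, and has cyclic image in $F$.

**(N2)** $\mathcal N(\gamma,n)$ acts trivially by conjugation on $\Sigma/\langle\langle\gamma^n\rangle\rangle$.

For (N1), pushing $x_5$ around $\gamma$ is the quotient of the twists about the two boundary curves of an annulus around $\gamma$. For (N2), $T_\delta^n$ changes a based loop by inserting conjugates of $\gamma^{\pm n}$.

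### The metric

By Deligne–Mostow [DM], with all five weights equal to $2/5$, the orbifold $\overline M$ with order $5$ along each $D_{ij}$ is a compact quotient of the unit ball $\mathbb B\subset\mathbb C^2$. The preimage of the boundary is a locally finite union of complex geodesics, the *mirrors*. At most two mirrors pass through any point, and they meet orthogonally. We use the metric
$$\frac{|dz|^2}{1-|z|^2}+\frac{|\langle dz,z\rangle|^2}{(1-|z|^2)^2},\tag{1}$$
which has curvature at most $-1$. We pull it back to the universal cover $\mathcal T$ of $M$.

An *admissible pair* $(\Lambda,e)$ consists of a finite index subgroup $\Lambda\le\Gamma$ and a $\Lambda$-invariant function $e$ from curves to positive multiples of $5$, such that $T_\delta^{e(\delta)}\in\Lambda$ for all $\delta$. Let $N_e\trianglelefteq\Lambda$ be generated by these powers, and let $X_e$ be the metric completion of $\mathcal T/N_e$. If $e$ divides $e'$ pointwise, the natural map $X_{e'}\to X_e$ is $1$-Lipschitz.

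**Proposition 2.1.** *$X_e$ is a CAT$(-1)$ complex surface. It is the universal cover of a compact effective orbifold with fundamental group $\Lambda/N_e$ and projective underlying variety. Near each point, the map $X_e\to\mathbb B$ has the form*
$$(z_1,z_2)=(\zeta_1^{k_1},\zeta_2^{k_2}).\tag{2}$$
*Here $k_j=e(\delta)/5$ if $\{\zeta_j=0\}$ lies over a mirror and corresponds to the curve $\delta$, and $k_j=1$ otherwise.*

*Proof.* The normalization of $\overline M$ in the finite cover $\mathcal T/\Lambda$ is projective. Near a point over a crossing of the boundary, this cover corresponds to the subgroup $\Lambda\cap\langle T_\delta,T_{\delta'}\rangle$ of $\mathbb Z^2$. That subgroup contains $\langle T_\delta^{e(\delta)},T_{\delta'}^{e(\delta')}\rangle$, so a neighbourhood of the point is a finite quotient of the chart (2). The same holds at the other points.

These charts define a compact orbifold. By van Kampen's theorem its fundamental group is $\Lambda/N_e$.

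Allcock [Al] proved that a cover branched over mutually orthogonal totally geodesic submanifolds of real codimension two, with local groups generated by powers of the meridians, keeps the nonpositive upper curvature bound of the base. So the charts are locally CAT$(-1)$. By [BH, III.𝒢.2.15], the orbifold is developable and its universal cover is complete and CAT$(-1)$. This cover contains $\mathcal T/N_e$ with complement of real codimension two, so it is $X_e$. ∎

**Lemma 2.2.** *Fix $x\in\mathcal T$ and $R>0$. There are a finite set $\mathcal S$ of Dehn twists and an integer $\ell$ such that every $g\in\Gamma$ with $d(x,gx)\le R$ is a product of $\ell$ powers of elements of $\mathcal S$.*

*Proof.* Cover $\overline M$ by finitely many images $U$ of small balls, so that each $\pi_1(U\cap M)$ is generated by at most two commuting meridians. Choose $\epsilon>0$ so that every path of length at most $3\epsilon$ lies in some $U$. Choose a finite $\epsilon$-net in $M$ containing the base point.

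A loop in $M$ of length at most $R+1$ is homotopic in $M$ to a concatenation of boundedly many paths of length at most $3\epsilon$ between net points. Each of these is homotopic to a loop in some $U\cap M$, followed by one of finitely many fixed paths. Thus $g$ is a product of boundedly many factors $T^iT'^jg_0$, where the twists $T,T'$ and the element $g_0$ range over finite sets. Finally, write each $g_0$ as a product of twists. ∎

## 3. A convex building

### The thimble

The punctured disc
$$\Theta^\circ=\{(u,\bar u):0<|u|<1\}\subset M$$
is a component of the fixed set of $\iota(u,v)=(\bar v,\bar u)$. This involution preserves the orbifold $\overline M$, so it lifts to antiholomorphic isometries of $\mathbb B$. Hence $\Theta^\circ$ is totally geodesic.

The closure of $\Theta^\circ$ in $\overline M$ is the image of a bigon. Its centre is $D_{12}\cap D_{34}$, one side lies in $D_{24}$, the other lies in $D_{13}$, and both corners map to $D_{13}\cap D_{24}$. To see this near $(1,1)$, write $u=e^{-t+i\theta}$ with $t>0$, and use the blow-up charts $(t,\theta/t)$ and $(\theta,t/\theta)$.

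An antiholomorphic isometry fixing $0\in\mathbb B$ is antilinear. So, in suitable ball coordinates whose axes include the mirrors through $0$, the bigon has these local forms:

* $\{z_1\ge0,\ z_2\ge0\}$ at a corner;
* $\{z_1\ge0,\ z_2\in\mathbb R\}$ at an interior point of a side;
* $\{z_2=\bar z_1\}$ at the centre, where $\iota$ exchanges the two mirrors.

Let $\widehat\Phi$ be the infinite cyclic cover of the bigon branched at its centre, and lift it to the completion of $\mathcal T$. Its deck group is generated by
$$c=T_\varepsilon T_{\varepsilon'}^{-1}\in\Sigma,$$
where $\varepsilon,\varepsilon'$ are disjoint curves of types $12$ and $34$. They have the same image $\beta$ in $S$.

Number the sides $E_j$ of $\widehat\Phi$ consecutively, so that $cE_j=E_{j+2}$. The side $E_j$ is fixed pointwise by a twist $T_j$, alternately of types $13$ and $24$. We have $cT_jc^{-1}=T_{j+2}$. The curves of $T_j$ and $T_{j+1}$ are disjoint and cobound an annulus containing only $x_5$. So these two twists commute, and the curves of all the $T_j$ have the same image $\alpha$ in $S$.

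Define
$$W^\circ=\langle c,\ s_j\ (j\in\mathbb Z)\mid cs_jc^{-1}=s_{j+2},\ [s_j,s_{j+1}]=1\rangle .$$
Define $\rho:W^\circ\to\Gamma$ by $c\mapsto c$, $s_j\mapsto T_j^5$, and $\chi:W^\circ\to\mathbb Z$ by $c\mapsto0$, $s_j\mapsto1$. Then
$$p(\rho(w))=T_\alpha^{5\chi(w)}.\tag{3}$$

### The building

Let $d\ge2$, and let $m$ be a positive multiple of $60$. Put
$$W=W^\circ/\langle\langle s_j^d,\ c^m\rangle\rangle=A\rtimes\mathbb Z/m,$$
where $A$ is the graph product of copies of $\mathbb Z/d$ over a cycle of length $2m$. Let $\Phi=\widehat\Phi/\langle c^m\rangle$. This is a right-angled $2m$-gon with a cone point at its centre. Let $Z=(W\times\Phi)/\!\sim$, where
$$(wc,y)\sim(w,cy),\qquad (ws_j,y)\sim(w,y)\quad\text{for }y\in E_j .$$
Thus $Z$ is the right-angled building of $A$. It is simply connected [BH, II.12], and $W$ acts on it faithfully, properly and cocompactly. We give it the length metric.

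Let $e_0$ be $5d$ on curves of types $13$ and $24$, and $m$ on all other curves. Then $(\Gamma,e_0)$ is admissible. Put $\beta_i=T_\alpha^{5i}(\beta)$ and
$$\mathcal N_0=\langle\mathcal N(\alpha,5d),\ \mathcal N(\beta_i,m):0\le i<d\rangle\le N_{e_0}.$$
Every $w\in W^\circ$ can be written $s_0^{dk}w'$ with $0\le\chi(w')<d$, and $\rho(s_0^d)\in\mathcal N_0$. Hence (3) shows that
$$\mathcal N_0\text{ contains all }\rho(W^\circ)\text{-conjugates of }T_j^{5d},\ T_\varepsilon^m,\ T_{\varepsilon'}^m.\tag{4}$$
In particular, $\rho(\ker(W^\circ\to W))\le\mathcal N_0$.

**Proposition 3.1.** *Let $(\Lambda,e)$ be admissible, with $e_0\mid e$ and $\mathcal N_0\le N_e$. Then $(w,y)\mapsto\rho(w)y$ defines an isometric embedding $Z\to X_e$. In particular, $\rho$ embeds $W$ as an undistorted subgroup of $\Gamma/N_{e_0}$.*

*Proof.* The map is well defined by (4), and it is $1$-Lipschitz. Since $X_e\to X_{e_0}$ is also $1$-Lipschitz, we may assume $e=e_0$. By [BH, II.4.14], it suffices to show that the map is locally an isometric embedding. By equivariance, we check this at points of $\Phi$, using the charts (2).

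Near an interior point of $\Phi$, the map is a bijection onto the fixed set of a local isometry lifting $\iota$. At the centre this set is $\{\zeta_2=\bar\zeta_1\}$. Fixed sets are convex, so the claim holds at these points.

At a corner, $k_1=k_2=d$, and $s_j,s_{j+1}$ multiply $\zeta_1,\zeta_2$ respectively by a primitive $d$-th root of unity. So a neighbourhood in $Z$ maps bijectively onto $\{\zeta_1^d\ge0,\ \zeta_2^d\ge0\}$. Retract the chart onto this set as follows. If $\operatorname{Re}\zeta_j^d\le0$, send $\zeta_j$ to $0$. Otherwise send it to the point of the nearest ray whose $d$-th power is $\operatorname{Re}\zeta_j^d$. This retraction is continuous and covers the map
$$(z_1,z_2)\mapsto(\max(\operatorname{Re}z_1,0),\ \max(\operatorname{Re}z_2,0)).$$

This map does not increase lengths. Indeed, replacing $\langle dz,z\rangle$ by its real part in (1) gives the Klein metric of real hyperbolic $4$-space. That metric is at most (1), and agrees with it on the real disc. In the Klein model, coordinate projections are nearest point projections, so they do not increase lengths.

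A retraction that does not increase lengths makes the inclusion locally isometric. At an interior point of a side, use the same argument with $z_2\mapsto\operatorname{Re}z_2$. ∎

### Encoding a group

**Proposition 3.2.** *Let $G$ be finitely presented. There is $d\ge2$ such that, for every $m$ divisible by $60$, $W$ has a finite index subgroup $H$ with the following properties.*

1. *$\chi\equiv0\pmod d$ on $H$.*
2. *$H$ acts freely on $Z$ away from the centres of the faces.*
3. *$H/H^t\cong G$, where $H^t$ is generated by the stabilizers in $H$ of the centres.*

*Proof.* Let $L$ be a finite connected two-dimensional simplicial complex with $\pi_1(L)=G$ and vertex set $V$. List as $y_\sigma$ $(\sigma\in\mathbb Z/d)$ all permutations of $V$ whose support lies in a simplex, with $y_0=\mathrm{id}$. This defines $d$.

Let $W$ act on the right on $\Omega=V\times(\mathbb Z/d)^2$ by
$$\begin{aligned}(v,\sigma,\tau)\,c&=(y_\tau y_\sigma v,\sigma,\tau),\\ (v,\sigma,\tau)\,s_{-1}&=(v,\sigma+1,\tau),\\ (v,\sigma,\tau)\,s_0&=(v,\sigma,\tau+1).\end{aligned}$$
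Then $s_1=cs_{-1}c^{-1}$ sends $(v,\sigma,\tau)$ to $(y_{\sigma+1}^{-1}y_\sigma v,\sigma+1,\tau)$. So $s_0$ commutes with $s_{\pm1}$. Also $c^{60}$ acts trivially, since $y_\tau y_\sigma$ moves at most six points. Hence all relations of $W$ hold.

Let $H$ be the stabilizer of a point of $\Omega$. An element $w$ adds $\chi(w)$ to $\sigma+\tau$, which gives (1). The groups $\langle s_{-1},s_0\rangle$ and $\langle s_0,s_1\rangle$ act freely on $\Omega$, which gives (2).

Consider $K=\Omega\times_WZ$. Reading off orbits gives its cells.

* There are two vertices $v,v'$ for each $v\in V$.
* There are edges $a(v,\sigma)$ from $v$ to $(y_\sigma v)'$, and edges $b(v,\tau)$ from $v'$ to $y_\tau v$.
* There is one disc for each $c$-orbit in $\Omega$. The disc of $(v,\sigma,\tau)$ is attached along $a(v,\sigma)\,b(y_\sigma v,\tau)\,a(y_\tau y_\sigma v,\sigma)\cdots$, continued until the orbit closes.

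Send $v$ and $v'$ to $v\in L$, and extend linearly over edges. Each attaching loop then maps to a point or into a connected union of at most two simplices, which is contractible. So we obtain a map $K\to L$.

We claim that it is an isomorphism on $\pi_1$. Contract the disjoint bigons $(v,0,0)$, which identifies $v$ with $v'$. If $y_\sigma v=v$, the discs $(v,\sigma,0)$ and $(v,0,\sigma)$ kill $a(v,\sigma)$ and $b(v,\sigma)$.

Suppose instead that $y_\sigma v=w\ne v$, and let $y_\tau$ be the transposition $(v\,w)$. The disc $(v,\sigma,\tau)$ gives $a(v,\sigma)=b(w,\tau)^{-1}$. So the class $[v,w]$ of $a(v,\sigma)$ depends only on $v$ and $w$. The disc $(w,\tau,\sigma)$ gives $b(v,\sigma)=[w,v]^{-1}$.

Finally, the discs $(v,\sigma,0)$, with $y_\sigma$ a transposition or a $3$-cycle, give $[v,w][w,v]=1$ for each edge of $L$, and $[v,w][w,z][z,v]=1$ for each triangle. Thus the edge-path groupoid of $L$ maps onto that of the contracted complex, and $K\to L$ provides a left inverse. This proves the claim.

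In particular $K$ is connected, so $K=H\backslash Z$. By Armstrong's theorem [Ar], its fundamental group is the quotient of $H$ by the subgroup generated by elements with a fixed point. This gives (3). ∎

## 4. Isolating the building

Call a group *good* if it is hyperbolic and virtually compact special. Finitely generated virtually free groups are good. A subgroup is *separable* if it is an intersection of finite index subgroups. We use two results.

**(S1)** Quasiconvex subgroups of good groups are separable (Haglund–Wise [HW]). In particular, finitely generated subgroups of finitely generated virtually free groups are separable.

**(S2)** If $Q$ is good and $g_1,\dots,g_r\in Q$, then $Q/\langle\langle g_1^n,\dots,g_r^n\rangle\rangle$ is good for all sufficiently divisible $n$.

Statement (S2) is the cyclic case of Wise's malnormal special quotient theorem [Wi; AGM, §2]. To reduce to its usual form, discard the $g_i$ of finite order. The others are conjugate into finitely many pairwise non-conjugate maximal elementary subgroups $P_j$, which form an almost malnormal quasiconvex family. For sufficiently divisible $n$, their $n$-th powers generate finite index normal subgroups of the $P_j$ lying in any prescribed finite index subgroups.

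Fix $G$, and fix $d$ as in Proposition 3.2. Since $\alpha$ belongs to a free basis of $\Sigma$, the group $\Sigma/\langle\langle\alpha^{5d}\rangle\rangle$ is virtually free. By (S2), we may fix a multiple $m$ of $60$ such that
$$Q_0=\Sigma/\langle\langle\alpha^{5d},\beta_0^m,\dots,\beta_{d-1}^m\rangle\rangle$$
is good. This fixes $W$, $Z$ and $H$.

**Proposition 4.1.** *For every $R>0$ there is an admissible pair $(\Lambda,e)$ such that:*

1. *$e_0\mid e$ and $\mathcal N_0\le N_e$, and $e=m$ on the $\rho(W^\circ)$-translates of $\varepsilon$ and $\varepsilon'$;*
2. *$\rho$ embeds $H$ in $\overline\Gamma=\Lambda/N_e$;*
3. *$d(Z,gZ)\ge R$ in $X_e$ for all $g\in\overline\Gamma\setminus H$.*

*Proof.* Take $x\in\widehat\Phi\cap\mathcal T$, and choose $r_0$ so that $Hx$ is $r_0$-dense in $Z$. Let $\mathcal S$ and $\ell$ be given by Lemma 2.2 for the distance $R+2r_0$.

*Step 1: reduction to finitely many short elements.* Put $A_0=\{1\}$. For $j=1,\dots,\ell$, consider the finitely many twists $aTa^{-1}$ with $a\in A_{j-1}$ and $T\in\mathcal S$. Let $\mathcal C_j$ be the set of images in $S$ of their curves. By (S2), choose a multiple $n_j$ of $5dm$ such that
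$$Q_j=Q_{j-1}/\langle\langle\gamma^{n_j}:\gamma\in\mathcal C_j\rangle\rangle$$
is good. Then put
$$A_j=\{aT^k:a\in A_{j-1},\ T\in\mathcal S,\ 0\le k<n_j\}.$$

Let $\mathcal N\le N_{e_0}$ be generated by $\mathcal N_0$ and all $\mathcal N(\gamma,n_j)$ with $\gamma\in\mathcal C_j$. The identity
$$aT^{qn_j+k}=(aTa^{-1})^{qn_j}\,aT^k$$
shows by induction that any product of $j$ powers of elements of $\mathcal S$ lies in $\mathcal NA_j$. Hence
$$g\in\Gamma,\quad d_{\mathcal T}(x,gx)\le R+2r_0\quad\Longrightarrow\quad g\in\mathcal NA_\ell.\tag{5}$$

Let $H^\circ\le W^\circ$ be the preimage of $H$. By (3), $\rho(H^\circ\cap\ker\chi)$ lies in $\Sigma$, which normalizes $\mathcal N$. So
$$\widetilde H=\rho(H^\circ\cap\ker\chi)\,\mathcal N$$
is a subgroup of $\Gamma$. It contains $\rho(H^\circ)$, by Proposition 3.2(1) and because $\rho(s_0^d)\in\mathcal N$.

*Step 2: $P=\widetilde H\cap\Sigma$ is separable in $\Sigma$.* Write $Q=Q_\ell=\Sigma/\mathcal R$. By (N1), $\mathcal R\le\Sigma\cap\mathcal N$. By (N2), $(\Sigma\cap\mathcal N)/\mathcal R$ is central in $Q$.

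By (4), $P/(\Sigma\cap\mathcal N)$ is a quotient of $H$. The composite $H\to P/(\Sigma\cap\mathcal N)\to\Gamma/N_{e_0}$ is injective by Proposition 3.1, so this quotient is $H$ itself. Since $H$ contains a nonabelian free group, the hyperbolic group $Q$ is non-elementary and has finite centre.

Thus $Q\to\Gamma/N_{e_0}$ maps $P/\mathcal R$ onto the undistorted subgroup $H$ with finite kernel. Homomorphisms are Lipschitz for word metrics, so $P/\mathcal R$ is undistorted in $Q$. It is therefore quasiconvex, and separable by (S1).

*Step 3: $\widetilde H$ is separable in $\Gamma$.* Let $g\notin\widetilde H$. The group $p(\widetilde H)=p(\mathcal N)$ is finitely generated by (N1), hence separable in $F$. So we may assume $p(g)\in p(\mathcal N)$. After multiplying by an element of $\mathcal N$, we may assume $g\in\Sigma\setminus P$.

By Step 2, there is a finite index characteristic subgroup $\Sigma_1\le\Sigma$ with $g\notin P\Sigma_1$. The group $\Gamma/\Sigma_1$ is an extension of $F$ by a finite normal subgroup, so it is virtually free. The image of $\widetilde H$ in it is finitely generated. It does not contain the image of $g$, because $\widetilde H\Sigma_1\cap\Sigma=P\Sigma_1$. Now apply (S1).

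*Step 4: the cover.* By Step 3, choose a finite index subgroup $\Lambda\ge\widetilde H$ with $\Lambda\cap A_\ell\subset\widetilde H$. Let $e(\delta)$ be the least positive multiple of $e_0(\delta)$ with $T_\delta^{e(\delta)}\in\Lambda$. The pair $(\Lambda,e)$ is admissible.

Each generator $T_\delta^n$ of $\mathcal N$ lies in $\Lambda$ and has $e_0(\delta)\mid n$. Hence $e(\delta)\mid n$, and $\mathcal N\le N_e$. Together with (4) and Proposition 3.1, this gives assertions 1 and 2.

Suppose that $g\in\overline\Gamma$ and $d(Z,gZ)<R$. Some $g'\in HgH$ moves $x$ by less than $R+2r_0$ in $X_e$. So $g'$ has a lift to $\Lambda$ that moves $x$ by less than $R+2r_0$ in $\mathcal T$. By (5), this lift is $\nu a$ with $\nu\in\mathcal N$ and $a\in A_\ell\cap\Lambda\subset\widetilde H$. Hence $g'\in H$, and so $g\in H$. ∎

## 5. Proof of Theorem B

We keep the notation of §4. The constants in the next lemma are independent of $R$, which we will choose last.

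**Lemma 5.1.** *For every $D>0$ there is $r$, independent of $R$, such that $d(y,hy)>D$ whenever $h\in H\setminus\{1\}$, $y\in X_e$ and $d(y,Z)\ge r$.*

*Proof.* We first find $\eta>0$, independent of $R$, such that $d(y,hy)\ge\eta$ whenever $d(y,Z)\ge1$.

The action of $H$ on $Z$ is proper and cocompact. So the elements without a fixed point in $Z$ have translation lengths bounded below. The same bound holds on $X_e$, because projection to $Z$ is equivariant and $1$-Lipschitz.

Any other $h\ne1$ fixes the centre $o$ of a face. By Proposition 4.1(1), a ball of some fixed radius $\epsilon<1$ about $o$ is the model (2) with $k_1=k_2=m/5$. There $h$ acts by $(\zeta_1,\zeta_2)\mapsto(\lambda\zeta_1,\lambda^{-1}\zeta_2)$, with $\lambda\ne1$ an $m$-th root of unity. Its displacement on the sphere of radius $\epsilon$ is bounded below independently of $R$. Displacement is convex and vanishes at $o$, so the bound persists outside the ball. This gives $\eta$.

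Now let $y_1$ be the projection of $y$ to the closed $1$-neighbourhood of $Z$, which is convex. The quadrilateral $y,y_1,hy_1,hy$ has angles at least $\pi/2$ at $y_1$ and $hy_1$, and $d(y_1,hy_1)\ge\eta$. CAT$(-1)$ comparison gives $d(y,hy)\ge2d(y,y_1)-\kappa$, where $\kappa$ depends only on $\eta$. ∎

We use Gromov's rotating families in the form of Dahmani–Guirardel–Osin [DGO, §5.1].

> Let a group act on a $\delta$-hyperbolic geodesic space, $\delta>0$, preserving a $200\delta$-separated set of *apices*. Let $(G_a)$ be an equivariant family of subgroups, with $G_a$ fixing the apex $a$. Assume it is *very rotating*: if $g\in G_a\setminus\{1\}$, if $d(x,a),d(y,a)\in[20\delta,40\delta]$, and if $d(gx,y)\le15\delta$, then every geodesic from $x$ to $y$ contains $a$. Then every element of the group generated by the $G_a$ either lies in some $G_a$ or is loxodromic.

Form a graph $\mathcal G$ whose vertices are the points of $X_e$, together with one apex for each coset $gH\subset\overline\Gamma$. Join two points of $X_e$ when their distance is at most $1$. Join the apex $gH$ to every point of the closed $r$-neighbourhood of $gZ$.

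Coning off uniformly quasiconvex subgraphs preserves hyperbolicity, with controlled constant [KR, Prop. 2.6]. Our neighbourhoods are convex subsets of a CAT$(-1)$ space. So $\mathcal G$ is $\delta$-hyperbolic for a universal constant $\delta\ge1$.

Choose $r$ by Lemma 5.1 with $D=100\delta$, and then put $R=2r+200\delta$. By Proposition 4.1(3), the apices are $200\delta$-separated. Assign the group $gH^tg^{-1}$ to the apex $gH$. This is well defined, since $H^t$ is normal in $H$.

This family is very rotating. It suffices to check this at the apex $a=H$. Suppose $g,x,y$ are as in the definition, and some geodesic from $x$ to $y$ misses $a$. Follow it by a geodesic from $y$ to $gx$. The resulting path has length at most $95\delta$ and misses $a$. By separation, it misses every other apex too. A vertex nearest to $x$ is then a point of $X_e$, outside the $r$-neighbourhood of $Z$, which $g$ moves by at most $95\delta+1$. This contradicts the choice of $r$.

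Now let $h\ne1$ lie in $H\cap\langle\langle H^t\rangle\rangle$, the normal closure being taken in $\overline\Gamma$. Since $h$ fixes the apex $H$, it is not loxodromic. So $h\in G_a$ for some apex $a$. If $a\ne H$, then thinness of bigons shows that $h$ moves the point at distance $30\delta$ from $a$ on a geodesic $[a,H]$ by at most $15\delta$. This contradicts the very rotating condition. Hence $a=H$ and $h\in H^t$. We have proved that
$$G\cong H/H^t\quad\text{embeds in}\quad\Pi=\overline\Gamma/\langle\langle H^t\rangle\rangle .$$

It remains to realize $\Pi$. By Proposition 4.1(3), the stabilizer in $\overline\Gamma$ of the centre of a face of $Z$ lies in $H$. It is cyclic and acts freely on a punctured neighbourhood in $X_e$. So the centres with nontrivial stabilizer give finitely many isolated orbifold points of $[X_e/\overline\Gamma]$.

Replace these points by the minimal resolutions of the underlying cyclic quotient singularities. The exceptional sets are chains of rational curves, hence simply connected. By van Kampen's theorem, the resulting orbifold $\mathcal Y$ has fundamental group $\Pi$. Its underlying variety is projective.

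The fundamental group of such an effective orbifold is that of a smooth projective surface. This is the realization lemma of [HuW], who credit the construction to an OpenAI preprint. We recall the argument.

The bundle $\mathbb P\big((\mathcal O\oplus T\mathcal Y)^{\oplus3}\big)$ has orbifold fundamental group $\Pi$. Its underlying variety is projective, since a power of $\mathcal O(1)$ descends and is relatively ample. Every eigenspace of a nontrivial isotropy element has codimension at least $3$. So the locus of trivial isotropy is a smooth quasi-projective variety with fundamental group $\Pi$, and its complement has codimension at least $3$. A general two-dimensional linear section lies in this locus. It is a smooth projective surface, and has fundamental group $\Pi$ by the quasi-projective Lefschetz theorem. This proves Theorem B. ∎

## 6. Proof of Theorem C

The notation of this section is independent of §§2–5. Put $\Pi=\pi_1(Y)$.

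Choose a high power $\mathcal L$ of a very ample line bundle. We require that the sections of every positive power of $\mathcal L$ surject onto every subscheme of length at most $6$, and that a general member $Y_0=\{s_0=0\}$ of $|\mathcal L|$ has genus $g>0$. Choose $k\ge4$ so large that $H^1(Y,\mathcal L^{k-1})=0$ and $n=k\mathcal L^2\ge2g+5$.

### The curve

Let $V=H^0(\mathcal L)\oplus H^0(\mathcal L^k)$. Let $U\subset V$ consist of the pairs $(s,t)$ whose common zero scheme is $n$ reduced points. The complement $\Delta$ is irreducible, because it is the image of the irreducible variety
$$\{(y,s,t):s(y)=t(y)=0,\ (ds\wedge dt)(y)=0\}.$$

Pairs with $ds=dt=0$ at a common zero form a set of codimension at least $4$. Curvilinear subschemes of length $\ell\le6$, supported at $r$ points, depend on $\ell+r$ parameters. Each imposes $2\ell$ conditions on $(s,t)$. So pairs whose zero scheme contains one of type $(4)$, $(3,2)$ or $(2,2,2)$ form a set of codimension at least $3$.

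At every other point of $\Delta$, the zero scheme is finite. Its non-reduced part is one double point, two double points, or one curvilinear triple point. By the choice of $\mathcal L$, the space $V$ induces a versal deformation of this part. Accordingly, $\Delta$ is locally a smooth hypersurface, a normal crossing of two branches, or an ordinary cusp times a smooth factor.

A general plane section $C$ of $\mathbb P(\Delta)$ is therefore irreducible, with only nodes and ordinary cusps. By Zariski's hyperplane section theorem,
$$\pi_1(\mathbb P^2\setminus C)\cong\pi_1(\mathbb P(U)).$$

Following the $n$ zeros defines a homomorphism
$$\theta:\pi_1(U)\to\Pi^n\rtimes S_n,$$
which factors through $\pi_1(\mathbb P(U))$. So it suffices to lift the embedding $G\to\Pi^n$, $a\mapsto(a,1,\dots,1)$, to $\pi_1(U)$.

Since $H_1(G)=H_2(G)=0$, we have $H^2(G;A)=0$ for every trivial module $A$. Thus:

**(L)** *Homomorphisms from $G$ lift through central extensions.*

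### Braids on $Y_0$

Let $B$ be the $n$-string braid group of $Y_0$, and let $SB=\ker(B\to H_1(Y_0))$. Embed $Y_0$ by the complete system $|\mathcal L^k|_{Y_0}|$.

Shimada [Shim, Thm. 1.7] proved that the fundamental group of the complement of the dual hypersurface is naturally $SB$, provided that $g>0$, that $n\ge g+4$, and that a general plane section of this hypersurface has only nodes and ordinary cusps. The last condition follows from the dimension count and versality argument above, applied on $Y_0$. Indeed, a line bundle of degree at least $2g+5$ separates divisors of degree $6$.

Let $U'$ be the quotient of $U$ by scaling $t$. Then $\pi_1(U)\to\pi_1(U')$ is a central extension, and $\theta$ factors through it. The slice $s=s_0$ of $U'$ is an affine space bundle over the complement of the dual hypersurface. Its inclusion gives a homomorphism
$$\varphi:SB\to\pi_1(U').$$

Choose a general Lefschetz pencil through $Y_0$. Put $\Sigma=\pi_1(Y_0)$, and let $N\trianglelefteq\Sigma$ be normally generated by the vanishing cycles. Then $\Pi=\Sigma/N$.

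**Lemma 6.1.** *Each vanishing cycle is isotopic in $Y_0$ to a union of two arcs between the same two marked points, whose half-twists $\mu_1,\mu_2$ satisfy $\varphi(\mu_1)=\varphi(\mu_2)$. Each component of the complement of this union contains at least two marked points.*

*Proof.* Near the node, write the members of the pencil as $xy=\lambda$. Choose $t_0\in H^0(\mathcal L^k)$ vanishing at the node, transversely to both branches, with simple zeros elsewhere on the nodal curve. Choose $t_1$ not vanishing at the node. After rescaling, $t_0/t_1=x+y+\cdots$.

Consider the sections $t_0-\xi t_1$. For small $\lambda\ne0$, the function $t_0/t_1$ presents an annulus in $\{xy=\lambda\}$ as a double cover of a disc, branched at two points $\xi\approx\pm2\sqrt\lambda$. The loops around these two points give half-twists along arcs whose union is the core of the annulus.

Both loops are positive meridians of the smooth curve germ $4\lambda=\xi^2+\cdots$ in the $(\lambda,\xi)$-plane. The local complement of this germ has cyclic fundamental group. So the two loops are equal in $\pi_1(U')$.

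Outside finitely many members of the pencil, both the curves and the corresponding slices of $U'$ form locally trivial families. Transport the relation to $Y_0$ along a vanishing path avoiding these members. The last assertion holds because $\mathcal L^k$ has degree at least $4$ on each component of the nodal curve. ∎

Call two half-twists *transversal* if their arcs have four distinct endpoints and cross exactly once. Let $\widetilde B$ be the quotient of $B$ by the commutators of all transversal pairs. For a disc, this is Moishezon's group.

**Lemma 6.2.** *The map $\varphi$ factors through the image of $SB$ in $\widetilde B$.*

*Proof.* In Lemma 6.1, choose an arc between two other marked points that crosses the first arc once and misses the second. Its half-twist $\nu$ commutes with $\mu_2$. Hence $\varphi([\mu_1,\nu])=1$.

A transversal pair is supported in a disc with four marked points, and all such pairs are conjugate in $B$. The centralizer of a pair surjects onto $H_1(Y_0)$, because a fifth point can be pushed around any loop outside the disc. So all transversal pairs are conjugate under $SB$, and $\varphi$ kills all their commutators. ∎

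Let $\widetilde P\le\widetilde B$ be the image of the pure braid group, and let $J=\ker(\widetilde P\to\Sigma^n)$. Fix a disc containing all the marked points. Then $J$ is the normal closure in $\widetilde P$ of the standard pure braid generators $x_{ij}=x_{ji}$ of this disc, since these are meridians of the diagonals of $Y_0^n$.

**Lemma 6.3.** *$J$ lies in the third term of the upper central series of $\widetilde P$.*

*Proof.* Moishezon proved that, in his group for the disc, $\eta=[x_{12},x_{23}]$ is central and generates the commutator subgroup of the pure braids [ADKY, Lemma 3.1]. The group $B$ is generated by the braids of the disc, together with pushes of the last point along loops missing a small disc around the first three points. So $\eta$ is central in $\widetilde B$.

We work in $\overline P=\widetilde P/\langle\eta\rangle$, where the $x_{ij}$ commute. Computing the linking numbers of a transversal commutator gives
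$$x_{ij}x_{kl}=x_{ik}x_{jl}\qquad(i,j,k,l\text{ distinct}).\tag{6}$$
It suffices to prove that $z=[a,x_{ij}]=ax_{ij}a^{-1}x_{ij}^{-1}$ is central in $\overline P$ for every $a\in\overline P$.

Let $F_k\le\overline P$ be the group of pushes of the $k$-th point. These subgroups are normal and generate $\overline P$. If $k\notin\{i,j\}$, then $F_k$ is generated by the $x_{kl}$ and by pushes along loops missing the arc of $x_{ij}$. So $F_k$ centralizes $x_{ij}$. Being normal, it centralizes all conjugates of $x_{ij}$, and hence $z$.

Next, forget the $j$-th strand of a braid representing $a$, and restore it by doubling the $i$-th strand. The resulting braid $a'$ commutes with $x_{ij}$, and $a=fa'$ with $f\in F_j$. So $z=[f,x_{ij}]$.

By (6), $x_{ij}=x_{jl}\,x_{ik}x_{kl}^{-1}$, and the last two factors commute with $f$. Hence $z=[f,x_{jl}]$, which $F_i$ centralizes. By symmetry, $F_j$ also centralizes $z$. Thus $z$ is central. ∎

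### Lifting $G$

Let $\mathcal P\le\pi_1(U')$ be the image under $\varphi$ of the pure braids in $SB$. Let $\mathcal J\trianglelefteq\mathcal P$ be the image of $J$. By Lemmas 6.2 and 6.3, the map $\mathcal P\to\mathcal P/\mathcal J$ is a composite of three central extensions. Moreover, $\mathcal P/\mathcal J$ is a quotient $E/E_0$ of
$$E=\Big\{(a_1,\dots,a_n)\in\Sigma^n:\ \sum_i[a_i]=0\text{ in }H_1(Y_0)\Big\}.$$

Conjugate the relation of Lemma 6.1 within $SB$ so that it involves the first two marked points. Then $\mu_1\mu_2^{-1}$ gives an element $(v,v',1,\dots,1)\in E_0$, where $v$ represents the vanishing cycle.

For $a\in\Sigma$, the element $(a,1,a^{-1},1,\dots,1)$ lies in $E$. Taking commutators with such elements shows that $([a,v],1,\dots,1)\in E_0$. Conjugating by them then shows that $E_0$ contains $[\Sigma,N]$ in the first factor. So inclusion of the first factor induces a homomorphism
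$$[\Sigma,\Sigma]/[\Sigma,N]\longrightarrow\mathcal P/\mathcal J .$$

Its source is a central extension of $[\Pi,\Pi]$, which contains the perfect group $G$. By (L), the inclusion of $G$ lifts to this source, and so gives a map $G\to\mathcal P/\mathcal J$. By (L) again, this map lifts to $\mathcal P$, and then to $\pi_1(U)$.

The map $\theta$ kills $\mathcal J$ and induces the natural map $E\to\Pi^n$. So the composite of our lift with $\theta$ is $a\mapsto(a,1,\dots,1)$, which is injective. Hence $G$ embeds in $\pi_1(\mathbb P(U))\cong\pi_1(\mathbb P^2\setminus C)$. This proves Theorem C, and with it Theorem A. ∎

## References

[ADKY] D. Auroux, S. Donaldson, L. Katzarkov, M. Yotov, *Fundamental groups of complements of plane curves and symplectic invariants*, Topology 43 (2004); arXiv:math/0203183.

[AGM] I. Agol, D. Groves, J. Manning, *An alternate proof of Wise's malnormal special quotient theorem*, Forum Math. Pi 4 (2016).

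[Al] D. Allcock, *Asphericity of moduli spaces via curvature*, J. Differential Geom. 55 (2000); see also arXiv:math/9905167, §4.

[Ar] M. A. Armstrong, *The fundamental group of the orbit space of a discontinuous group*, Proc. Cambridge Philos. Soc. 64 (1968).

[BDM] G. Baumslag, E. Dyer, C. F. Miller III, *On the integral homology of finitely presented groups*, Topology 22 (1983).

[BH] M. Bridson, A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.

[BK] F. Bogomolov, L. Katzarkov, *Complex projective surfaces and infinite groups*, Geom. Funct. Anal. 8 (1998).

[Br] M. Bridson, *Controlled embeddings into groups that have no non-trivial finite quotients*, Geom. Topol. Monogr. 1 (1998).

[De] P. Deligne, *Le groupe fondamental du complément d'une courbe plane n'ayant que des points doubles ordinaires est abélien (d'après W. Fulton)*, Séminaire Bourbaki 1979/80.

[DGO] F. Dahmani, V. Guirardel, D. Osin, *Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces*, Mem. Amer. Math. Soc. 245 (2017).

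[DM] P. Deligne, G. D. Mostow, *Monodromy of hypergeometric functions and non-lattice integral monodromy*, Publ. Math. IHÉS 63 (1986).

[FM] B. Farb, D. Margalit, *A Primer on Mapping Class Groups*, Princeton, 2012.

[Hi] G. Higman, *Subgroups of finitely presented groups*, Proc. Roy. Soc. A 262 (1961).

[HuW] W. Hu, P. Wu, *Projective surfaces with infinite fundamental group and trivial profinite completion*, arXiv:2611.17847.

[HW] F. Haglund, D. Wise, *Special cube complexes*, Geom. Funct. Anal. 17 (2008).

[Ka] M. Kapovich, *Dirichlet fundamental domains and topology of projective varieties*, Invent. Math. 194 (2013).

[KR] I. Kapovich, K. Rafi, *On hyperbolicity of free splitting and free factor complexes*, Groups Geom. Dyn. 8 (2014).

[LT] C. Llosa Isenrich, R. Tessera, *On the Dehn functions of Kähler groups*, arXiv:1807.03677.

[PP] D. Panov, A. Petrunin, *Telescopic actions*, Geom. Funct. Anal. 22 (2012).

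[Shim] I. Shimada, *Generalized Zariski–van Kampen theorem and its application to Grassmannian dual varieties*, arXiv:0906.1074.

[Shir] T. Shirane, *A note on splitting numbers for Galois covers and $\pi_1$-equivalent Zariski $k$-plets*, Proc. Amer. Math. Soc. 145 (2017).

[To] D. Toledo, *Projective varieties with non-residually finite fundamental group*, Publ. Math. IHÉS 77 (1993).

[Wi] D. Wise, *The Structure of Groups with a Quasiconvex Hierarchy*, Ann. of Math. Stud. 209, 2021.

[YZ] S. Ye, K. Zhu, *Linearity and virtual poly-freeness of the fundamental group of plane curves of degree at most five*, arXiv:2512.08642.
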